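\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf #1}}

\begin{document}

\title[Logarithmic Corners for the Muskat Problem]
{The Stable Regime Muskat Singularity on the Half-plane: Universal Logarithmic Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zlato\v s proved by contradiction that small smooth Muskat interfaces touching an impermeable bottom become singular in finite time while their slopes stay bounded. We identify this singularity. For an open dense set of initial profiles with one non-degenerate contact point, and for all small amplitudes, a single front of the heavier fluid runs into the contact point. At the first singular time it leaves behind the universal profile $\pi x/\ln(1/x)$. The singularity is stable, the curvature blows up faster than $(T-t)^{-1}$, and the interface leaves every $C^{1,\alpha}$. For even data two fronts can collide. The profile is then $\kappa|x|/\ln(1/|x|)$, with a different explicit constant $\kappa=5.66\dots$.
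\end{abstract}

\maketitle

\section{Introduction and Main Results}

In the {\it Muskat problem}, two immiscible incompressible fluids of densities $\rho_1>\rho_0$ fill a porous medium and move according to Darcy's law \cite{Bear}. The problem is locally well-posed in the {\it stable regime}, in which the heavier fluid lies below a graph \cite{CG}. On the plane, such a graph can overturn \cite{CCFGL} and then lose smoothness in the unstable regime \cite{CCFG}. For continuous densities, finite time blow-up was recently announced in \cite{Dai,Zheng}.

Singularities of an interface whose slope stays bounded were found by Zlato\v s on the half-plane. He proved local well-posedness for $H^3$ interfaces that may touch the impermeable bottom \cite{Z1}, and then showed that arbitrarily small ones blow up \cite{Z2}. The argument is indirect. A smooth interface can neither leave the bottom nor steepen, so it would dissipate more potential energy than it has. This shows that a $C^{2,\gamma}$ norm blows up, but not where or how. It does not even show that the curvature becomes unbounded. Both papers suggest that the singularity forms where two invading fronts meet.

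Here we determine the singularity for generic small data with one contact point. It is a {\it logarithmic corner}, and its leading term, including the constant, is independent of the data. The two-front scenario does occur, but the generic mechanism involves only one front. To our knowledge, this is the first description of a bounded slope singularity for the two-phase Muskat problem. The bottom is essential in our arguments, and we do not settle the question from \cite{Z1,Z2} of whether such singularities exist on the whole plane.

\head{Basic setup.}
We scale time so that $\rho_1-\rho_0=1$ (it is $2\pi$ in \cite{Z1,Z2}). The height $f\ge0$ of the interface then solves
\begin{equation}\label{musk}
f_t=\cM[f]:=\frac1{2\pi}\,PV\int_\R\sum_\pm\frac{y\,(f_x(x)\pm f_x(x-y))}{y^2+(f(x)\pm f(x-y))^2}\,dy .
\end{equation}
Let $\cX$ be the set of all $\psi\in H^3_{\rm loc}(\R)$ such that $\psi-\psi_{\pm\infty}\in H^3(\R^\pm)$ for some constants $\psi_{\pm\infty}>0$, and
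\[
\psi>0\ \text{ on }\R\setminus\{0\},\qquad \psi(0)=0<\psi''(0).
\]
We give $\cX$ the topology of the norm $\|\cdot\|_{C^2(\R)}$.

For small data, the early evolution follows the porous medium equation
\begin{equation}\label{pme}
g_t=(gg_x)_x .
\end{equation}
Let $g^\pm$ solve \eqref{pme} with initial data $\psi\chi_{\{\pm x>0\}}$, and define the {\it waiting times}
\[
t_\pm:=\sup\{t\ge 0\,|\,g^\pm(0,t)=0\}.
\]
By \cite{ACK} we have $0<t_\pm\le t_c:=(3\psi''(0))^{-1}$.

\head{Main results.}
Below, $T$ is always the maximal time of existence of the $H^3$ solution from \cite{Z1}.

\begin{theorem}\label{T1}
Let $\psi\in\cX$ satisfy $t_+<t_-$. There is $\eps_0>0$ such that the following holds whenever $\eps\in(0,\eps_0)$, $\tilde\psi\in\cX$, and $\|\tilde\psi-\psi\|_{C^2}<\eps_0$. The solution to \eqref{musk} with $f(\cdot,0)=\eps\tilde\psi$ has $T<\infty$, and $f(\cdot,t)$ has exactly one zero $x_0(t)$ for each $t<T$. As $t\to T$, we have $x_0(t)\to x_*$ and $f(\cdot,t)\to f_*$ locally uniformly, for some $x_*$ and $f_*$.

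(i) As $x\to0^+$,
\[
f_*(x_*+x)=(1+o(1))\frac{\pi x}{\ln(1/x)}\qquad\text{and}\qquad f_*(x_*-x)=O(x^{3/2}).
\]

(ii) With $w(t):=\pi|\ln(T-t)|^{-1}$ we have, locally uniformly in $y\in\R$,
\[
\lim_{t\to T}\frac{f\big(x_0(t)+w(t)(T-t)y,\,t\big)}{w(t)^2(T-t)}=(y-1)_+ .
\]
\end{theorem}

\begin{theorem}\label{T2}
Let $\psi\in\cX$ be even and $t_+<t_c$, and let
\[
\kappa:=\pi\left(\int_0^\infty\frac{2se^{-s}}{s+2}\,ds\right)^{-1}=5.66\dots .
\]
Then Theorem \ref{T1} holds for even $\tilde\psi$, with $x_0\equiv0$ and two changes. Claim (i) becomes
\[
f_*(x)=(1+o(1))\frac{\kappa|x|}{\ln(1/|x|)}\qquad\text{as }x\to0 .
\]
In (ii) we take $w(t):=\kappa|\ln(T-t)|^{-1}$, and the limit is $(|y|-1)_+$.
\end{theorem}

The case $t_-<t_+$ is the mirror image of Theorem \ref{T1}. So the next result shows that the one-front singularity is generic. It also shows that the hypotheses of both theorems are easy to satisfy.

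\begin{theorem}\label{T3}
The set of $\psi$ with $t_+\ne t_-$ is open and dense in $\cX$. Moreover, for each $\xi>0$,
\[
\frac16\inf_{\pm x>0}\frac{x^2}{\psi(x)}\le t_\pm\le\left(e\,\xi^3\int_0^\infty\psi(\pm x)e^{-\xi x}dx\right)^{-1}.
\]
\end{theorem}

{\it Remarks.}
1. In Theorems \ref{T1} and \ref{T2}, $f_*$ is differentiable at $x_*$, so no true corner forms. But $f_*$ is not $C^{1,\alpha}$ there for any $\alpha>0$, and (ii) implies $(T-t)\|f_{xx}(\cdot,t)\|_{L^\infty}\to\infty$. The slope stays below $\eps\|\tilde\psi'\|_{L^\infty}$ by \cite{Z2}.
\smallskip

2. The proof also gives $\eps T\to t_+$ as $(\eps,\tilde\psi)\to(0,\psi)$.
\smallskip

3. Solutions to \eqref{pme} can form true corners at the waiting time \cite{ACV}, with slopes that depend on the data. So \eqref{pme} predicts the wrong singularity for every small $\eps>0$. The nonlocal corrections are small at each scale, but their sum over all scales diverges and erases the initial slope.
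\smallskip

4. We do not treat degenerate contact, or those $\psi$ with $t_+=t_-$ that are not covered by Theorem \ref{T2}.

\head{Discussion of the proofs and organization of the paper.}
There are two main difficulties. The first is to show that nothing breaks down before the front arrives. No comparison principle is available for \eqref{musk}, and the operator has order one at scales below $f$ but acts as a second order operator above that scale. After preliminaries in Section \ref{S2}, we show in Section \ref{S3} that certain kernels do have a sign at short range. This lets us transfer barrier arguments for $f$, $f_x$, and $f_{xx}$ from \eqref{pme} to \eqref{musk}. In Section \ref{S4} we deduce that the solution continues as long as $f/(x-x_0(t))^2$ is bounded.

The second difficulty is to follow the front through infinitely many scales. A front of slope $w$ solves \eqref{pme} up to a relative error of order about $w$, which we compute in Section \ref{S5}. In Section \ref{S6} we prove that closeness to a linear travelling wave improves from one scale to the next. This is a compactness argument in the tradition of De Giorgi (see \cite{KKV} for a flatness theorem for \eqref{pme}). In Section \ref{S7} we test the equation against an explicit solution of the adjoint linearized problem. If $\ell$ is the distance from the front to the contact point, we find that $1/w$ grows like $\frac1\pi\ln\frac1\ell$ for one front and like $\frac1\kappa\ln\frac1\ell$ for two. In Section \ref{S8} we show that small solutions enter this regime.

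\section{Preliminaries}\label{S2}

Constants $C$ may change from line to line, and $\jx:=\sqrt{1+x^2}$. We take $f(\cdot,0)\in\cX$ and assume throughout that
\[
\omega:=\|f_x(\cdot,0)\|_{L^\infty}
\]
is small. Equation \eqref{musk} is invariant under $f\mapsto\lambda^{-1}f(\lambda x,\lambda t)$.

We use the following facts from \cite[Theorems 1.1 and 1.2]{Z1} and \cite[Theorem 1.2]{Z2}. The solution is unique and classical. On compact subintervals of $[0,T)$, the function $f-f(\cdot,0)$ is bounded in $H^3(\R)$ and $f_t$ is bounded in $W^{1,\infty}(\R)$. Hence $f$ is continuous in time with values in $C^2(\R)$. Also $\inf f(\cdot,t)=0$, and $\sup f(\cdot,t)$ is non-increasing. Finally, $|f_x|\le\omega$ when $\omega\le\frac3{10}$.

\head{Two forms of the equation.}
Fix $t$ and write
\[
h:=f(x),\quad p:=f'(x),\quad v:=f(y),\quad r:=y-x,\quad z':=1+ip,\quad \zeta:=r-ih .
\]
Where $h>0$, the non-divergence form of \eqref{musk} from \cite[Sections 1 and 11]{Z1} reads
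\begin{equation}\label{nondiv}
\cM[f](x)=\frac12-\frac1{2\pi}\sum_\pm PV\!\int\im\frac{z'}{\zeta\pm iv}\,dy
=-\frac12+\frac1\pi\int\im\frac{z'v^2}{\zeta(\zeta^2+v^2)}\,dy .
\end{equation}
The second equality uses $PV\int\im(z'/\zeta)\,dy=\pi$. With $\Theta(s):=\arctan s-s$ we also have
\begin{equation}\label{div}
\cM[f]=\partial_x\Psi[f],\qquad \Psi[f](x):=\frac1{2\pi}\,PV\int\sum_\pm\Theta\Big(\frac{h\pm v}{x-y}\Big)dy ,
\end{equation}
because the two linear parts of $\Theta$ together contribute zero. The flux $\Psi[f]$ vanishes where $f$ does, and it is bounded in terms of $\|f\|_{L^\infty}$.

\begin{lemma}\label{smooth}
On $\{f>0,\ t>0\}$, all derivatives $\partial_x^jf$ and $\partial_t\partial_x^jf$ exist and are continuous.
\end{lemma}

\begin{proof}
This is the usual parabolic bootstrap. Where $f>0$, only the term with minus signs in \eqref{musk} is singular. Differentiating and freezing its kernel at $y=0$ shows that $p=f_x$ solves
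\[
p_t+\tfrac12(1+p^2)^{-1}(-\partial_x^2)^{1/2}p=b_1p_x+b_0 .
\]
Here $b_0,b_1\in L^\infty_tC^{k,\alpha'}_x$ locally whenever $p\in L^\infty_tC^{k,\alpha}_x$ locally, $k\ge1$, and $\alpha'<\alpha$. For such equations with $L^\infty_tC_x^{\alpha'}$ coefficients and source and zero initial data, \cite{MP} gives unique solvability and an estimate in $L_t^\infty C_x^{1,\alpha'}$. We apply this to difference quotients of a localization of $\partial_x^{k-1}p$ and gain one derivative. Starting from $(k,\alpha)=(1,\frac12)$, we obtain all $x$-derivatives. The time derivatives then come from \eqref{nondiv}.
\end{proof}

\begin{lemma}\label{bkm}
If $T<\infty$, then $f_{xx}$ is unbounded on $\R\times[0,T)$.
\end{lemma}

\begin{proof}
This follows from the proof of the a priori estimate in \cite[Sections 3--7]{Z1}, whose notation we use here, with $\gamma=\frac12$. The H\"older seminorm of $f''$ enters that proof only in the bounds on $M^-$, $L_3^-$, $L_5^-$, $J_4^-$, $J_5^+$, $J_6^+$, and $J_7^+$, and in later references to these. Each time it enters linearly. It bounds an increment of $f''$ over a distance at most $2|y|\le2$, and the result is integrated against at most $dy/|y|$. So it can be replaced by
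\[
\int_0^1\sup_{|a-b|\le2y}|f''(a)-f''(b)|\,\frac{dy}y\le C(1+\|f''\|_{L^\infty})\ln(e+N),
\]
where $N:=\|f\|_{\tilde H_\gamma}$ is the uniformly local $H^3$ seminorm from \cite[Section 10]{Z1}. The mollified solutions in \cite{Z1} therefore satisfy
\[
N'\le C(1+\|f\|_{C^2})^5N\ln(e+N).
\]
They converge in $C^2$, so this passes to $f$ as in \cite[Section 10]{Z1}. Hence $N$ stays bounded if $f_{xx}$ does, and the solution continues.
\end{proof}

\section{Comparison with the Porous Medium Operator}\label{S3}

Time is fixed in this section.

\begin{lemma}\label{cons}
Let $F\ge0$ be supported in $[-1,1]$, with $\|F\|_{C^7}\le w\le1$. Then on $\{F>0\}$ we have $|\partial_x^j(\cM[F]-(FF')')|\le Cw^3$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Let $z(y):=y+iF(y)$. For $\xi$ below the graph of $F$ put
\[
\Phi(\xi):=\frac1{2\pi i}\int\frac{F'(y)\,dy}{\xi-z(y)},
\]
and let $G(\xi):=\Phi(\xi)+\overline{\Phi(\bar\xi)}$ between the graph and its reflection. Plemelj's formula and \eqref{nondiv} give $\cM[F]=\im[z'G(z)]$. Classical estimates for Cauchy integrals give $|\Phi^{(k)}|\le Cw$ for $k\le4$, up to the graph.

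Replacing $z(x)-z(y)$ by $x-y$ in Plemelj's formula shows that $2\re\Phi(z(x))=F'+O(w^2)$ in $C^3$. Hence the real function $G(x)=2\re\Phi(x)$ also equals $F'+O(w^2)$ in $C^3$. By Taylor's formula, $G(z(x))=G(x)+iF(x)G'(x)+O(w^3)$ in $C^2$. So $\cM[F]=F'G+FG'+O(w^3)=(FF')'+O(w^3)$ in $C^2$.
\end{proof}

For a point $x$ with $h=f(x)>0$ and a length $L$, let
\[
U_L:=-\frac1\pi\int_{|r|>L}\frac{v^2\,dr}{r(r^2+v^2)},\qquad S_L:=\frac{h^2}{L^3}+\int\frac{v^2\,dr}{(L+|r|)^4}.
\]
These measure the drift and the strain caused at $x$ by distant fluid.

\begin{lemma}\label{comp}
For each $B\ge1$ there are $\delta,C>0$ such that the following holds when $\omega\le\delta$ and $0<h\le\delta L$. Let $j\in\{0,1,2\}$, $a_j=\pm1$, and $|a_i|\le BL^{i-j}$ for $i<j$. Assume that $F^{(i)}(x)=f^{(i)}(x)$ for $i\le j+1$, and that for $|r|\le L/B$ we have
\[
|F^{(i)}(x+r)|\le BhL^{-i}\quad(i\le7),\qquad a_jr^j(f-F)(x+r)\le0 .
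\]
Then at $x$,
\[
\sum_{i\le j}a_i\,\partial_x^i\cM[f]\le\sum_{i\le j}a_i\big[(FF')^{(i+1)}-U_Lf^{(i+1)}\big]+ChL^{-j}S_L .
\]
\end{lemma}

\begin{proof}
Take $\delta_1>0$ small depending on $B$, and $\delta\le\delta_1^2$. Cut off $F$ outside $\{|r|\le\delta_1L\}$, keeping it non-negative. After scaling, Lemma \ref{cons} gives $\partial_x^i\cM[F]=(FF')^{(i+1)}+O(h^3L^{-3-i})$ at $x$.

Regard the last integrand in \eqref{nondiv}, including the factor $\frac1\pi$, as a function of $(x,y,\lambda)$ with $\lambda=v^2$. Its $i$-th $x$-derivative $n_i(r,\lambda)$ involves only $f(x),\dots,f^{(i+1)}(x)$. So it is the same function for $f$ and for $F$. It vanishes at $\lambda=0$, and direct differentiation gives
\[
k_i:=\partial_\lambda n_i=\frac1\pi\,\partial_x^{i+1}\frac{rh}{D_-D_+},\qquad D_\pm:=r^2+(h\pm v)^2 ,
\]
where $\partial_x$ acts on $r=y-x$ and on $h=f(x)$.

First let $|r|\le\delta_1L$, with $v$ between $f(y)$ and $F(y)$. Then $|v-h|\le B\delta|r|$. Terms in which a derivative falls on $h$ gain a factor $B|r|/L$ or $Bh/L$. So with $a:=h+v$,
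\[
\frac{\pi r^{i+2}k_i}h=r^{i+2}(-\partial_r)^{i+1}\frac1{r(r^2+a^2)}+O\Big(\frac{B\delta_1}{D_+}\Big).
\]
By partial fractions, the main term is
\[
\frac{(i+1)!}{a^2}\Big[1-\re\Big(\frac r{r+\sqrt{-1}\,a}\Big)^{i+2}\Big],
\]
which lies between $1/D_+$ and $C/D_+$. Since $|a_i||r|^{j-i}\le B\delta_1$ for $i<j$, the sum $\sum a_ik_i$ has the sign of $a_jr^j$. Hence this range of $r$ contributes a non-positive amount to $\sum a_i\partial_x^i(\cM[f]-\cM[F])$.

For $|r|\ge\delta_1L$ and any $\lambda\ge0$ we have
\[
k_i=\frac{f^{(i+1)}(x)}\pi\,\frac r{(r^2+\lambda)^2}+O(hL^{-i}r^{-4}).
\]
Integrating in $\lambda$ and $r$, we see that this range contributes $-U_Lf^{(i+1)}+O(hL^{-i}S_L)$ to $\partial_x^i\cM[f]$, and $O(h^3L^{-3-i})$ to $\partial_x^i\cM[F]$.
\end{proof}

Now assume that $f(0)=0$, and define
\[
U:=-\frac1\pi\int\frac{f(y)^2\,dy}{y(y^2+f(y)^2)},\qquad S(x):=\int\frac{f(y)^2\,dy}{|y|^3(|x|+|y|)},\qquad \cN[f]:=\cM[f]+Uf' .
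\]
We write $S:=S(0)\ge S(x)$. For $A\ge1$ and $L\le|x|$, splitting the integrals at $|r|=|x|/A$ and at $|y|=2|x|$ gives
\begin{equation}\label{tails}
S_L+\frac{|U_L-U|}{|x|}\le C_A\Big(S(x)+\frac{h^2}{L^3}+\int_{|r|\le|x|/A}\frac{v^2\,dr}{(L+|r|)^4}\Big).
\end{equation}

\begin{lemma}\label{touch}
For each $A\ge1$ there are $\delta_A,C_A>0$ such that the following hold when $\omega\le\delta_A$ and $h=f(x)>0$.

(i) If $f(x+r)\le h+pr+\gamma r^2$ for $|r|\le|x|/A$, where $h\le A\gamma x^2$ and $\gamma|x|\le\delta_A$, then
\[
\cN[f](x)\le2\gamma h+p^2+C_A(\gamma^2|x|+S)(h+|xp|).
\]

(ii) If $F(x)=h$, and $\pm(f-F)\le0$ and $|F^{(i)}|\le Ah|x|^{-i}$ $(i\le7)$ hold within distance $|x|/A$ of $x$, then
\[
\pm\cN[f](x)\le C_A\big(hx^{-2}+S(x)\big)h .
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{comp} with $j=0$, and \eqref{tails}. In (i), let $F$ be the given polynomial and $L:=A^{-3/2}\sqrt{h/\gamma}\le|x|/A$. Then $|p|\le2h/L$ because $f\ge0$, and the last two terms in \eqref{tails} are at most $C_A\gamma^2|x|$. In (ii), take $L:=|x|$ and recall that $h\le\omega|x|$.
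\end{proof}

\section{The Contact Point and a Continuation Criterion}\label{S4}

\begin{lemma}\label{contact}
For each $t<T$, $f(\cdot,t)$ has exactly one zero $x_0(t)$, and $x_0'=U$ (computed with the origin at $x_0$). The function $c(t):=\frac12f_{xx}(x_0(t),t)$ is positive, and
\begin{equation}\label{ric}
-C(c+S)c\le c'\le6c^2+CSc .
\end{equation}
On any finite interval $[0,T')$ on which $S$ is bounded, $f\ge\alpha\min\{(x-x_0)^2,1\}$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Since $\inf f(\cdot,t)=0$ and the limits at $\pm\infty$ are positive, having a single non-degenerate zero is an open condition in $t$. Consider the maximal interval on which it holds. Near $x_0$, apply Lemma \ref{touch}(i) with $\gamma=c+o(1)$, and Lemma \ref{touch}(ii) with $F$ the tangent line. This gives
\[
-C(c+S)c-o(1)\le\frac{f_t+Uf_x}{(x-x_0)^2}\le6c^2+CSc+o(1)
\]
as $x\to x_0$, locally uniformly in $t$. So $|f_t+Uf_x|$ is bounded by a multiple of $f$ near $x_0$, which implies $x_0'=U$. Then \eqref{ric} follows.

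Now translate $x_0(t)$ to $0$ and let $F:=\alpha(t)x^2/(1+x^2)$, where $\alpha'=-C_1(1+S)\alpha$ with $C_1$ large and $\alpha(0)$ small. By Lemma \ref{touch}(ii), $f/F$ cannot first reach $1$ at a point $x\ne0$. By \eqref{ric}, it cannot do so at $x=0$. This proves the lower bound, and shows that the maximal interval is $[0,T)$.
\end{proof}

{\it From now on we work in the frame of the contact point}, so that $f(0,t)=0$ and $f_t=\cN[f]$. In barrier arguments we consider the first time of touching, after multiplying the barrier by a constant close to $1$ if necessary. For barriers that vanish quadratically at $0$, touching at $0$ is understood as above and is excluded by \eqref{ric}.

\begin{lemma}\label{slope}
If $f\le ax^2$ on $\R\times[t_1-a^{-1},t_1]$, then at time $t_1$ we have
\[
|f_x|\le C\big(a|x|+a^{5/2}|x|^3f^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
By scaling and translation, let $a=t_1=1$. Then $S\le4\omega$. For large $N$ let
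\[
W:=\frac{N|x|}t,\qquad P(q,x,t):=W\Big(2-\frac q{x^2}\Big)+\frac{W^2|x|}{\sqrt q}.
\]
We claim that $|f_x|<P(f,x,t)$ for $x\neq 0$ and $t\in(0,1]$. Since $P\ge W$, this holds for small $t$, for small $|x|$, and for large $|x|$. Consider a first point of equality. After reflection we may assume that $f_x=P\le\omega$ there.

Let $L:=h/P\le|x|/N$, and let $F$ solve $F'=P(F,\cdot,t)$ with $F(x)=h$. ODE comparison gives $r(f-F)(x+r)\le0$. So Lemma \ref{comp} applies with $j=1$, $a_1=1$, $a_0=-P_q$, and a universal $B$. From $|f_x|\le P(f,\cdot,t)$ we also get $f(x+r)\le h+CP|r|$ for $|r|\le|x|/2$. Hence the right-hand side of \eqref{tails} is at most $C(1+P^3/h)$. A computation gives
\[
(FF')''-P_q(FF')'=P^2(qP)_{qq}+3PP_x+q(P_{xx}+2PP_{xq}).
\]
Let $s:=h/x^2$ and $\Gamma:=-(qP)_{qq}=h^{-1}(2Ws+\frac14W^2s^{-1/2})$. At our point we obtain
\[
0\le\partial_t\big(f_x-P(f,x,t)\big)\le-P^2\Gamma+C\Big(\frac Pt+\frac{P^2}{|x|}+\frac{P^4}h\Big).
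\]
Since $\Gamma\ge2N/(t|x|)$, the first two error terms are at most $CN^{-1}P^2\Gamma$. Next, $h\Gamma\ge W^{5/3}/C$ by the weighted AM--GM inequality. Also $W$ and $W^2s^{-1/2}$ are both at most $P\le\omega$. So
\[
P^2\le8W^2+2W^4s^{-1}\le C\omega^{1/3}h\Gamma .
\]
This is a contradiction when $N$ is large and $\omega$ is small.
\end{proof}

\begin{lemma}\label{cont}
If $T<\infty$, then $f/x^2$ is unbounded on $\R\times[0,T)$.
\end{lemma}

\begin{proof}
Assume it is bounded. Then so is $S$, and Lemmas \ref{contact} and \ref{slope} give $f_x^2\le Qf$ for $t\ge\frac T2$ and some $Q$. Let $b>0$ be a small universal constant. We claim that if $K$ is large enough, then for $t\in[\frac T2,T)$ and $x\neq 0$,
\begin{equation}\label{two}
|f_{xx}|<K\qquad\text{and}\qquad|f_{xx}|+\frac{2f_x^2}f<\frac K2\Big(1+\frac{Kf}{b^2}\Big).
\end{equation}
This contradicts Lemma \ref{bkm}. Both inequalities hold at $t=\frac T2$. They also hold with a margin near $x=0$, because $c$ is bounded. Consider a first point at which one of them becomes an equality, and let $k:=f_{xx}(x)$ and $\mu:=Kh/b^2$.

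{\it Equality in the second.} Then $\mu\le2$. Let $\pm$ be the sign of $k$, and $L:=\sqrt{h/K}$, so that $h/L\le2b$. Let $F$ solve
\[
\pm F''+\frac{2F'^2}F=\frac K2\Big(1+\frac{KF}{b^2}\Big),\qquad F(x)=h,\quad F'(x)=p .
\]
The function $\tilde F(s):=F(x+Ls)/h$ solves $\pm\tilde F''+2\tilde F'^2/\tilde F=\frac12(1+\mu\tilde F)$, with $\tilde F(0)=1$ and $|\tilde F'(0)|\le\sqrt{Q/K}$. By ODE comparison, $\pm(f-F)\le0$ within distance $L/B$ of $x$, for a universal $B$. Also $f$ and $F$ agree to third order at $x$.

We apply Lemma \ref{comp} with $j=2$ to the time derivative of the difference of the two sides. All drift terms vanish, because this difference is maximal at $x$. If $\tilde F'(0)=0$ and $\beta:=\frac{1+\mu}2$, then $\tilde F''(0)=\pm\beta$ and $\pm\tilde F''''(0)=-4\beta^2\pm\frac12\mu\beta$. In that case the porous medium terms add up to
\[
K^2\big[\pm(\tilde F''''+3\tilde F''^2)-\tfrac\mu2\tilde F''\big](0)=K^2(-4\beta^2\pm3\beta^2)\le-\tfrac14K^2 .
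\]
By continuity they are at most $-\frac18K^2$ when $K$ is large. Since $f(x+r)\le2h+\min\{Qr^2,|r|\}$, the error is $CKS_L\le CK^2(b+Q/K)$. So the time derivative is negative, a contradiction.

{\it Equality in the first.} Then $\mu\ge1$ and $f_{xxx}(x)=0$, and we use a nonlinear lower bound as in \cite{CGSV}. With $Z_\pm:=\zeta\pm iv$, \eqref{nondiv} gives
\[
\partial_tf_{xx}=-\frac1{2\pi}\sum_\pm\int\im\Big[\frac{3ikz'}{Z_\pm^2}+\frac{2z'^3}{Z_\pm^3}\Big]dy .
\]
Since $|Z_-|\ge|\zeta|$, the term with $Z_-$ is $O(K/h+h^{-2})=O(K^2b^{-4})$. Let $d:=v-h-pr$. Then $Z_+=z'r(1+i\gamma)$ with $\gamma:=d/(z'r)$, and $|\gamma|\le\min\{2\omega,K|r|\}$. Expanding in $\gamma$ shows that the other integrand is
\[
\frac{6+O(\omega)}{r^4}\Big(\frac{kr^2}2-d\Big)+O\Big(\frac{K|\gamma|^2}{r^2}\Big).
\]
The last term integrates to $O(\omega K^2)$. The quantity $\frac12kr^2-d$ has the sign of $k$, and its size is at least $\frac14Kr^2$ for $|r|\ge8\omega/K$. So $\partial_t|f_{xx}|\le-K^2/(C\omega)+CK^2b^{-4}<0$ when $\omega$ is small, again a contradiction.
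\end{proof}

\section{Expansion of the Flux}\label{S5}

Given $t_0\ge0$ and $\ell,w>0$, let
\begin{equation}\label{resc}
u(x,t):=\frac1{w\ell}\,f\Big(\ell x,\,t_0+\frac\ell w\,t\Big).
\end{equation}
By \eqref{div}, with $U$ computed for the function $wu$,
\begin{equation}\label{mass}
\partial_t\int_0^xu=w^{-2}\big(\Psi[wu]+Uwu\big)=:uu_x+R .
\end{equation}
In this section time is fixed, $w$ is small, and
\begin{equation}\label{hyp}
u\le A\min\{x^2,\jx^{5/4}\},\qquad|u_x|\le\min\big\{A\jx^3(1+wu^{-1/2}),\,w^{-1}\big\}.
\end{equation}
Constants depend on $A$. For $|r|\le1$, \eqref{hyp} gives $|u(x+r)-u(x)|\le C\jx^3d(r)$, where
\[
d(r):=|r|+\min\{(w|r|)^{2/3},|r|/w\}\le2|r|+w^2 .
\]

\begin{lemma}\label{rough}
We have $R=R_0+\partial_xR_1$, where
\[
|R_0|\le C\jx^9(w^{9/10}u+w^{11/10}),\qquad|R_1|\le C\jx^9(w^{9/10}u+w^{6/5}).
\]
\end{lemma}

\begin{proof}
For $\rho\in[w^{1/10},1]$, write the middle term of \eqref{mass} as $J_0+J_-+J_+$. Here $J_\pm$ are the parts of the two integrals in \eqref{div} over $|r|<\rho$, and $J_0$ is the rest, including the term with $U$.

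With $h=wu(x)$ and $v=wu(y)$, the full integrand in \eqref{div} is
\begin{equation}\label{long}
\frac1{2\pi r}\int_{-h}^h\frac{(v+s)^2\,ds}{r^2+(v+s)^2}=\frac h\pi\,\frac{v^2}{r(r^2+v^2)}+O\Big(\frac{h^3}{|r|^3}\Big).
\end{equation}
For $\rho<|r|\le1$ we use the first form and pair $r$ with $-r$. For $|r|>1$ we use the second form. When $|y|\ge2\jx$, its main term and the integrand of $Uh$ add up to $O(h|x|v^2y^{-4})$. This gives
\[
|J_0|\le C\jx^9wu/\rho .
\]
From $|\Theta(s)|\le|s|^3$ we get
\[
|J_-|\le C\jx^9w\int_0^\rho d(r)^3r^{-3}dr\le C\jx^9w\rho .
\]

By antisymmetry, $J_+=\partial_xZ$ with
\[
Z(x):=-\frac1{2\pi w^2}\iint_{y<x<y'<y+\rho}\Theta\Big(\frac{w(u(y)+u(y'))}{y'-y}\Big)dy\,dy' .
\]
Replace $u(y)+u(y')$ by $2u(x)$. Since $|\Theta'(s)|\le\min\{1,s^2\}$, treating $y'-y\le w^2$ and $y'-y\ge w^2$ separately bounds the resulting error by $C\jx^9w(u|\ln w|+\rho^2)$. Since $\int_0^\infty r\,\Theta(q/r)\,dr=-\frac\pi4q^2$ for $q\ge0$, what remains is
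\begin{equation}\label{short}
-\frac1{2\pi w^2}\int_0^\rho r\,\Theta\Big(\frac{2wu}r\Big)dr=\frac{u^2}2-\frac{4wu^3}{3\pi\rho}+O\Big(\frac{w^3u^5}{\rho^3}\Big).
\end{equation}
Now take $\rho=w^{1/10}$.
\end{proof}

\begin{lemma}\label{fine}
Let $\nu\in\{0,1\}$, $X\in[A^{-1},1]$, and $\bar u(x):=(x-X)_++\nu(-x-X)_+$. Let $\varphi$ vanish on $(-\infty,0]$, with $|\varphi^{(i)}|\le Ae^{-x/2}$ for $i\le3$. If $w\to0$ and $u-\bar u\to0$ locally uniformly, then uniformly in $X$ and $\varphi$,
\[
\frac1w\int R\varphi\,dx=\frac1\pi\int_X^\infty\varphi\,\bar u\,\Big[-\ln\frac{x-X}X+\nu\ln\frac{x+X}X\Big]dx+o(1).
\]
\end{lemma}

\begin{proof}
We use the same splitting with a fixed small $\rho$. Then $J_-$ contributes $O(\rho)$. By \eqref{long} and dominated convergence, $J_0/w$ may be replaced by $\frac1\pi\bar u\,I$, where
\[
I(x):=\int\Big(\frac{\chi_{\{|r|>\rho\}}}{r^3}-\frac1{y^3}\Big)\bar u(y)^2\,dy .
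\]

With $B(r,q):=r\,\Theta(q/r)$, which is even in $r$, symmetrization gives
\[
\int J_+\varphi\,dx=\frac1{4\pi w^2}\iint_{|r|<\rho}\frac{\varphi(y)-\varphi(x)}r\,B\big(r,wu(x)+wu(y)\big)\,dy\,dx .
\]
Replace the last factor by the average of $B(r,2wu(x))$ and $B(r,2wu(y))$. Since $|B_{qq}|\le2q/r^2$ and $\int_0^\rho d(r)^2r^{-2}dr\le C\rho$, this costs $O(w\rho)$. By symmetry we may then use only $B(r,2wu(x))$. Next replace the difference quotient by $\varphi'(x)$. The even part of the error is $O(r^2)$ and $|B|\le q^3/r^2$, so this also costs $O(w\rho)$. By \eqref{short},
\[
\frac1w\int R\varphi\,dx=\frac1\pi\int\varphi\,\bar u\,\Big[I-\frac{4\bar u\bar u_x}\rho\Big]dx+O(\rho)+o(1).
\]
For $x>X+\rho$, elementary integration shows that this bracket equals the one in the lemma. The interval $[X,X+\rho]$ contributes $O(\rho)$ to both integrals. Now let $\rho\to0$.
\end{proof}

\section{Improvement of Flatness}\label{S6}

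Fix $\nu\in\{0,1\}$. If $\nu=1$, we assume that $f$ is even. With $u$ from \eqref{resc}, let
\[
\bar u:=(x+t-1)_++\nu(-x+t-1)_+,\qquad M(x,t):=\int_0^x(u-\bar u),
\]
and let $\|M\|^2:=\int_0^\infty M^2\chi\,dx$ with $\chi:=(1+x)^{-40}$. Note that $\bar u$ solves \eqref{pme} for $t<1$.

We call $(t_0,\ell,w,\Pi)$ {\it admissible} if $u(x,0)\le3\jx^{5/4}$ on $\R$, and $u(x,0)\le\Pi x^2$ on $[0,\frac12]$ (and also on $(-\infty,0]$ if $\nu=0$). For a constant $K\ge1$, its {\it excess} is
\[
E:=\|M(\cdot,0)\|+K(w^{9/10}+\Pi).
\]

\begin{lemma}\label{step}
There are universal $\theta\in(0,10^{-3})$ and $A_0,C_0$, and for each $\Lambda\ge1$ there are $K,\eta>0$, such that the following holds. Let $(t_0,\ell,w,\Pi)$ be admissible, and $E,\omega\le\eta$. Assume that
\begin{equation}\label{alt}
\text{either }\ \omega\le\Lambda w,\quad\text{or $u$ is defined and satisfies $u\le A_0x^2$ for $t\in[-1,0]$.}
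\end{equation}

(i) Then $u$ exists for $t\in[0,1-\theta]$. There it satisfies $u\le A_0\min\{x^2,\jx^{5/4}\}$, as well as \eqref{hyp} with $A$ depending only on $\Lambda$. Also $u\le2\Pi x^2$ on $[0,\frac\theta2]$ (and on $(-\infty,0]$ if $\nu=0$), and
\begin{equation}\label{en}
\sup_t\|M\|^2+\int_0^{1-\theta}\!\!\int_0^\infty(u+\bar u)M_x^2\,\chi\,dx\,dt\le C_0E^2 .
\end{equation}

(ii) There are $t'\in[1-2\theta,1-\theta]$ and $\ell',w'$ such that $(t_0+t'\ell/w,\ \ell',\ w',\ 3\Pi\ell'/\ell)$ is admissible and satisfies \eqref{alt}. If $E'$ is its excess, then
\[
\Big|\frac{w'}w-1\Big|+\Big|\frac{\ell'}\ell-(1-t')\Big|\le C_0E,\qquad E'\le\frac E2+K(w')^{9/10}.
\]
\end{lemma}

\begin{proof}
We choose the constants in the order $\theta,A_0,K,\eta$, and $o(1)$ refers to $\eta\to0$. We work on the maximal subinterval of $[0,1-\theta]$ on which $u$ exists and $u\le A_0\min\{x^2,\jx^{5/4}\}$. There \eqref{hyp} holds by \eqref{alt} and Lemma \ref{slope}. Moreover, Lemma \ref{touch}(i) and \eqref{ric} become, in terms of $u$,
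\begin{equation}\label{bar}
u_t\le2\gamma u+u_x^2+o(1)(u+|xu_x|),\qquad c'\le6c^2+o(1)c,
\end{equation}
provided $\gamma\le C$ and $w\gamma|x|=o(1)$. In each use below, either $|x|\le1$ or $\gamma x^2\le Cu$. So the last condition holds, because $wu\le\omega|x|$.

\head{Growth and energy.}
Let $F:=(3+t)\jx^{5/4}+Ne^{Nt}$. If $F$ touches $u$ from above, we take $\gamma=C\jx^{-3/4}$. Then $2\gamma F+F_x^2\le\frac12F_t$ for a large universal $N$, while $F+|xF_x|\le CF_t$. This contradicts \eqref{bar}. So
\begin{equation}\label{growth}
u\le C_1\jx^{5/4},\qquad\text{with $C_1$ universal.}
\end{equation}

On $x>0$ we have $M(0,t)=0$ and
\begin{equation}\label{Meq}
M_t=\tfrac12\big((u+\bar u)M_x\big)_x+R_0+\partial_xR_1 .
\end{equation}
Multiply by $M\chi$ and integrate. By \eqref{growth}, $(u+\bar u)\chi_x^2\le C\chi^2$. We also have $|M_x|^3\le(u+\bar u)M_x^2$. So Lemma \ref{rough} and Young's inequality give
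\[
\frac d{dt}\|M\|^2+\frac12\int_0^\infty(u+\bar u)M_x^2\,\chi\,dx\le C\|M\|^2+C_Aw^{9/5},
\]
with $C$ universal. This yields \eqref{en} when $K$ is large. Interpolating with the bound $d(r)\le2|r|+w^2$ on the increments of $u$, we get
\begin{equation}\label{sup}
|u-\bar u|\le C_{A,Y}E^{2/5}\qquad\text{on }[0,Y],\text{ for each }Y .
\end{equation}

\head{The region ahead of the front.}
Let $\theta'\in[\theta,2\theta]$, and for $t\le1-\theta'$ consider on $[0,\frac9{10}\theta']$ the barrier
\[
F:=(1+t)\Big[\Pi x^2+\frac1{100}(x-b(t))_+^2\Big],\qquad b(t):=\frac{(7-t)\theta'}{10}.
\]
By \eqref{sup}, it can only touch $u$ at points $x\le\frac8{10}\theta'$. With $\gamma=\frac1{25}$ we have $2\gamma F+F_x^2\le\frac14F\le\frac12F_t$, and again $F+|xF_x|\le CF_t$. So \eqref{bar} gives $u\le F$. Hence
\begin{equation}\label{prec}
u\le2\Pi x^2\qquad\text{for }0\le x\le\tfrac35\theta',\quad t\le1-\theta' .
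\end{equation}
If $\nu=0$, the barrier $(1+t)\Pi x^2$ gives the same bound on $(-\infty,0]$.

Take $A_0:=16C_1\theta^{-2}$. Then \eqref{growth} and \eqref{prec} improve the assumed bound on $u$ by a factor of $2$. Together with Lemma \ref{cont}, this proves (i).

\head{Linearization.}
If (ii) fails for all choices of $K,\eta$, there is a sequence of counterexamples with $K\to\infty$ and $E,\omega\to0$. Let $s:=x+t-1$. By \eqref{en}, $M/E$ converges weakly along a subsequence to some $m$ with $\|m(\cdot,t)\|\le C$. The error terms in \eqref{Meq} are $o(E)$. The flux $(u+\bar u)M_x/(2E)$ is locally bounded in $L^2$, so by \eqref{sup} its weak limit is $s_+m_x$. Hence $m_t=(s_+m_x)_x$ on $x>0$. Since $\Pi=o(E)$, we have $m(\cdot,0)=0$ on $[0,\frac12]$. So $m=0$ where $s<0$ and $t>\frac12$.

We claim that the convergence is strong in $L^2((0,1)\times(\frac12,1-\theta))$. Let $d>0$ be small. On $\{s\ge d\}$ this follows from \eqref{en}, \eqref{Meq}, and the Aubin--Lions lemma. On $\{s\le-d\}$, the functions $M/E$ are non-negative and converge weakly to $0$. They are also bounded there, because $M$ is non-decreasing in $x$ on $\{s<0\}$. So they converge strongly.

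It remains to exclude concentration at $s=0$. The bound on $\iint sM_x^2$ in \eqref{en} gives $\iint_{0<s<d}M^2\le Cd|\ln d|\,E^2$. For the other side, multiply \eqref{Meq} by $M\min\{1,(-s)_+/d\}$ to get
\[
\iint_{-d<s<0}M^2\le Cd\,E^2+\iint_{-d<s<0}u^2M+o(E^2).
\]
The last integral is $o(E^2)$, because on $\{s<0\}$ we have $\iint u^3\le CE^2$ and $u\to0$ uniformly. This proves the claim.

In the variables $(s,t)$ and for $t>\frac12$, the function $m$ is supported in $\{s\ge0\}$ and solves $m_t=(sm)_{ss}-2m_s$ on $\R$. Its Laplace transform solves $\hat m_t+\xi^2\hat m_\xi+2\xi\hat m=0$. Solving along characteristics and inverting, we obtain for $s,\tau>0$
\[
m(s,\tfrac12+\tau)=\int_0^\infty\frac{e^{-(s+y)/\tau}}\tau\sum_{n\ge0}\frac{(y/\tau)^n(s/\tau)^{n+1}}{n!\,(n+1)!}\,m(y,\tfrac12)\,dy .
\]
After passing to a subsequence, there is $t'\in[1-2\theta,1-\theta]$ at which $M/E\to m$ in $L^2(0,1)$. The formula shows that
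\[
|m(s,t')-as_+-bs_+^2|\le Cs_+^3\qquad\text{for }s\le1,
\]
where $|a|,|b|\le C$ and $C$ does not depend on $\theta$.

\head{The next scale.}
Let $\lambda:=1-t'-aE$, $\ell':=\lambda\ell$, and $w':=(1+2bE)w$. The primitive of $(1+2bE)(x-\lambda)_+-\bar u(x,t')$ is $E(as_++bs_+^2)+O(E^2\jx)$. So the function $M'$ associated with the new quadruple satisfies
\[
\limsup\frac{\|M'(\cdot,0)\|^2}{E^2}\le C\theta^{-5}\Big(\int_0^1x^6\big(1+\tfrac x\theta\big)^{-40}dx+\theta^{40}\Big)\le C\theta^2 .
\]
Here the term $\theta^{40}$ accounts for $x\ge1$, via \eqref{en}. For small $\theta$ this gives the bound on $E'$.

The new rescaled function at its initial time is $u(\lambda x,t')/((1+2bE)\lambda)$. It is at most $|x|+o(1)$ for $|\lambda x|\le1$. By \eqref{growth}, it is at most $C\theta^{1/4}|x|^{5/4}$ elsewhere. So it is below $3\jx^{5/4}$ when $\theta$ is small. The rest of admissibility follows from \eqref{prec} with $\theta'=1-t'$, and the second alternative in \eqref{alt} follows from (i). Thus (ii) holds far along the sequence, a contradiction.
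\end{proof}

\section{The Logarithmic Law}\label{S7}

Let $\kappa_0:=\pi$ and $\kappa_1:=\kappa$.

\begin{lemma}\label{law}
Assume the hypotheses of Lemma \ref{step}, with $\eta$ small and $\omega$ small enough depending on $\Lambda$ and $\eta$. Then $T\le t_0+2\ell/w$, and the conclusions of Theorem \ref{T1} (if $\nu=0$) or Theorem \ref{T2} (if $\nu=1$) hold for $f$.
\end{lemma}

\begin{proof}
Small excess forces $w\le2\omega$, since otherwise $M_{xx}\le-\frac12$ on $(1,2)$. So for small $\omega$ we can iterate Lemma \ref{step} indefinitely. We obtain quadruples $(t_j,\ell_j,w_j,\Pi_j)$ with excesses $E_j\le\eta$. The solution exists up to time $\lim t_j\le t_0+2\ell/w$. This limit is $T$, because $f(2\ell_j,t_j)/\ell_j^2\ge w_j/(2\ell_j)\to\infty$. Since $w_{j+1}\ge\frac9{10}w_j$, for all large $j$ we have
\begin{equation}\label{late}
E_j\le3Kw_j^{9/10},\qquad\Pi_j\le w_j^2,\qquad\Pi_j\le C\ell_j^{3/4}.
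\end{equation}

\head{Change of the slope in one step.}
Define the $C^{1,1}_{\rm loc}(0,\infty)$ function
\[
G(y):=\begin{cases}-y^{-2}&0<y\le1,\\ (y-2)e^{1-y}&y\ge1,\end{cases}
\qquad\text{and let}\qquad V_j:=\ell_j^{-2}\int_0^\infty f(x,t_j)\,G(x/\ell_j)\,dx .
\]
We have $\int_1^\infty G=0$ and $\int_1^\infty(y-1)G=1$, so $V_j=w_j(1+O(E_j))$. We claim that when \eqref{late} holds,
\begin{equation}\label{drift}
V_{j+1}-V_j=-\frac{1+o(1)}{\kappa_\nu}\,w_j^2\,\ln\frac{\ell_j}{\ell_{j+1}},
\end{equation}
where $o(1)\to0$ as $w_j\to0$.

We use the notation of Lemma \ref{step} for step $j$. Let $\xi(x)$ be smooth, with $\xi=0$ for $x\le\frac\theta4$ and $\xi=1$ for $x\ge\frac\theta2$. Put
\[
\phi_X(x):=\xi(x)X^{-2}G(x/X),\qquad\phi(x,t):=\phi_{1-t}(x).
\]
Inserting $\xi$ changes $V_j/w$ and $V_{j+1}/w$ by $O(\Pi)$. Replacing $\phi_\lambda$ by $\phi_{1-t'}$ in $V_{j+1}/w$ costs $O(E^2)$. For the contribution of $\bar u$, this is because $\int_1^\infty G=0$. For that of $M_x$, it follows by integration by parts. So
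\[
\frac{V_{j+1}-V_j}w=\Big[\int u\phi\,dx\Big]_{t=0}^{t=t'}+o(w).
\]

A direct computation shows that $\phi_t+\bar u\phi_{xx}=0$ and $\int\bar u^2\phi_{xx}\,dx=0$. So \eqref{mass} yields the exact identity
\[
\frac d{dt}\int u\phi\,dx=\frac12\int M_x^2\,\phi_{xx}\,dx-\int R\phi_x\,dx .
\]
By \eqref{en} and H\"older's inequality, the time integral of the first term is $O(E^{4/3})=O(w^{6/5})$.

Write $\phi_x=\varphi_1+\varphi_2$, where $\varphi_1$ is as in Lemma \ref{fine} and $\varphi_2$ is Lipschitz and supported in $[\frac\theta4,1-t]$. On this support $u\le Cw^{1/3}$ by \eqref{sup}, so $\int R\varphi_2=o(w)$ by Lemma \ref{rough}. Lemma \ref{fine}, with the substitution $x=(1-t)(1+s)$, now gives
\begin{align*}
\frac{1-t}w\int R\phi_x\,dx+o(1)&=\frac1\pi\int_0^\infty s(2-s)e^{-s}\big[-\ln s+\nu\ln(s+2)\big]ds\\
&=\frac1\pi\int_0^\infty s^2e^{-s}\Big[\frac1s-\frac\nu{s+2}\Big]ds=\frac1{\kappa_\nu}.
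\end{align*}
Integrating in $t$ proves \eqref{drift}.

Since $w_j\le2\omega$ is small, \eqref{drift} forces $w_j\to0$. Summing the increments of $1/V_j$ then gives $w_j\sim\kappa_\nu/|\ln\ell_j|$. Also $E_j\to0$, so $T-t_j\sim\ell_j/w_j$. Claim (ii) of the theorems now follows from \eqref{sup} and Lemma \ref{step}(i).

Let $\tau:=T-t$. We have $f\le C\min\{x^2/\tau,|x|,1\}$, so $|U|\le C|\ln\tau|$ near $T$, and $x_0(t)$ converges. The limit $f_*$ exists because $f$ is uniformly Lipschitz and $\Psi[f]$ is bounded.

\head{The final profile.}
From now on let $w:=\kappa_\nu/|\ln\tau|$ and $\ell:=w\tau$. For $t$ near $T$ and $|x|\ge\ell$, Lemma \ref{step}(i) gives
\begin{equation}\label{outer}
f\le Cw|x|\,(|x|/\ell)^{1/4},\qquad S(x)\le Cw\,\tau^{-1}(\ell/|x|)^{1/2}.
\end{equation}
Fix a small $\delta>0$, then a large $Y\ge\delta^{-2}$, and then $t_*$ close to $T$. On $\{x\ge Y\ell(t),\ t\ge t_*\}$ let
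\[
F_\pm:=\frac{\kappa_\nu x}{\ln(e+1/x)}\,\exp\Big(\pm\big[2\delta-(\ell/x)^{1/2}\big]\Big)\,H_\pm(x),
\]
where $H_+:=1+C_+(x/\ell(t_*))^{1/4}$ and $H_-:=(1+C_-x)^{-1}$.

By claim (ii), $F_-<f<F_+$ for $x\in[Y\ell,2Y\ell]$. For suitable $C_\pm$ the same holds at $t=t_*$, and for large $x$. By \eqref{outer}, $C_+$ can be taken independent of $Y$ and $t_*$. Then
\[
\frac{F_\pm}{x^2}\le\frac C\tau\Big(\frac\ell x\Big)^{5/8},\qquad\pm\,\partial_t\ln F_\pm\ge\frac1{3\tau}\Big(\frac\ell x\Big)^{1/2}.
\]
So Lemma \ref{touch}(ii) and \eqref{outer} exclude touching. Letting $t\to T$, then $x\to0$, and then $\delta\to0$, we obtain $f_*(x_*+x)\sim\kappa_\nu x/\ln(1/x)$.

Finally let $\nu=0$, and on $\{x\le-\ell\}$ use the barrier
\[
F:=\frac{\delta\,\ell(t_*)^{1/2}}{T-t_*}\,|x|^{3/2}\exp\big(-(\ell/|x|)^{1/2}\big).
\]
By \eqref{late}, $f\le C\ell^{3/4}x^2/\tau$ for $x\le0$. Together with \eqref{outer}, this gives $f<F$ at $t=t_*$ and for $x\in[-2\ell,-\ell]$, once $t_*$ is close to $T$. Since $F/x^2\le\delta\tau^{-1}(\ell/|x|)^{1/2}$, touching is excluded as before. So $f_*(x_*-x)=O(x^{3/2})$.
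\end{proof}

\section{Proofs of Theorems \ref{T1}--\ref{T3}}\label{S8}

We use the following classical facts about bounded non-negative solutions to \eqref{pme} with Lipschitz data \cite{V1,V2}. They are unique among bounded distributional solutions, depend continuously on the data, and obey the comparison principle. Their Lipschitz constants do not increase, and $g_{xx}\ge-\frac1{3t}$. The integral of the difference of two ordered solutions is conserved. If the support has a left endpoint, then it is a continuous, non-increasing, and concave function of $t^{1/3}$.

Comparison with $\alpha(x-b)_+^2/(1-6\alpha(t-s_0))$ gives the following.

\smallskip
\noindent(W) {\it If $g(x,s_0)\le\alpha(x-b)_+^2$ for $x\le b+d$, and $g(b+d,\cdot)\le\alpha d^2$ on $[s_0,s_1]$, where $12\alpha(s_1-s_0)\le1$, then $g\le2\alpha(x-b)_+^2$ on $(-\infty,b+d]\times[s_0,s_1]$.}
\smallskip

\head{A weighted inequality.}
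Weighted integrals were used to bound waiting times in \cite{CS}. We need a sharp version. Let $g$ solve \eqref{pme}, with $0\le g\le Cx_+$ for $t\le t_*$. For $\sigma>0$ let $\tau:=t_*-t$, $l:=\sigma(x-\sigma\tau)$, and $\phi:=\tau^{-1}e^{-x/(\sigma\tau)}$. Then
\[
\frac d{dt}\int_0^\infty(g-l_+)\phi\,dx=\frac1{2\sigma^2\tau^2}\int_0^\infty(g^2-2gl+l_+^2)\,\phi\,dx\ge0 .
\]
The integral on the left tends to $0$ as $t\to t_*$. So for all $t<t_*$,
\begin{equation}\label{lap}
\int_0^\infty(g-l_+)\,e^{-x/(\sigma\tau)}dx\le0 .
\end{equation}

In particular, $\int_0^xg^+\le Cx^3/(t_+-t)$. Combining this with $g^+_{xx}\ge-\frac1{3t}$, and using (W) for small $t$, we see that $g^+/x^2$ is bounded up to any time $t<t_+$. It is not bounded up to $t_+$, because (W) would then extend the waiting time. The same holds for $g^-$. Up to time $\min t_\pm$, the solution with initial datum $\psi$ is $g^++g^-$.

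\head{Proof of Theorem \ref{T3}.}
The lower bound follows by comparison with the quadratic solutions above. The upper bound is \eqref{lap} at $t=0$, with $\sigma=1/(\xi t_\pm)$.

If $\tilde\psi\to\psi$ in $\cX$, then $\tilde\psi/\psi\to1$ uniformly. Multiplying the datum by a constant divides $t_\pm$ by that constant. So $t_\pm$ are continuous on $\cX$ by comparison, which proves openness.

Suppose that $t_+=t_-$. Let $\xi$ be smooth and non-decreasing, with $\xi=0$ on $(-\infty,1]$ and $\xi=1$ on $[2,\infty)$. The datum $(1+\mu\xi(x/\delta))\psi$ is within $C\mu$ of $\psi$ in $C^2$, uniformly in $\delta\le1$, and it has the same $t_-$. As $\delta\to0$, its solution $g^+$ converges to one with waiting time $t_+/(1+\mu)$. So for small $\delta$ its right waiting time is less than $t_-$. \qed

\smallskip
From now on $\psi$ is as in Theorem \ref{T1} or Theorem \ref{T2}. In both cases $t_+\le t_-$ and $t_+<t_c$. So we can fix a constant
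\[
c_*\ge\max\Big\{\frac1{3(t_c-t_+)},\frac1{t_+}\Big\}.
\]
Let $\psi_n\to\psi$ in $\cX$ and $\eps_n\to0$. Let $f_n$ be the solution with datum $\eps_n\psi_n$, in the frame of its contact point, and put $u_n(x,t):=\eps_n^{-1}f_n(x,t/\eps_n)$.

\begin{lemma}\label{limit}
Let $t_1<t_+$. For large $n$, $u_n$ exists on $[0,t_1]$, and $u_n\to g^++g^-$ locally uniformly. There is $r_0>0$ such that $u_n\le c_*x^2$ on $[-r_0,r_0]\times[0,t_1]$ for all large $n$.
\end{lemma}

\begin{proof}
Choose $A>2c_*$ with $g^++g^-\le\frac A2x^2$ for $t\le t_1$. Consider the maximal subinterval of $[0,t_1]$ on which $u_n$ exists and $u_n\le Ax^2$. The $u_n$ are uniformly bounded and uniformly Lipschitz in $x$, so \eqref{hyp} holds with $w=\eps_n$ and a larger constant. By \eqref{mass}, Lemma \ref{rough}, and uniqueness for \eqref{pme}, we have $u_n-g^+-g^-\to0$ locally uniformly on these intervals.

Let $F:=\alpha(t)x^2+\mu(t)|x|^3$, where
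\[
\alpha'=6\alpha^2+\delta\alpha,\qquad\alpha(0)=\tfrac12\psi''(0)+\delta,\qquad\mu'=N\mu .
\]
Take $\delta$ so small that $\alpha\le\frac34c_*$ on $[0,t_+]$, and $\mu(0)$ so large that $\psi_n\le F(\cdot,0)$. At a touching point we have $\mu|x|\le A$. Lemma \ref{touch}(i) with $\gamma=\alpha+6\mu|x|$ then gives
\[
\partial_tu_n\le6\alpha^2x^2+CA\mu|x|^3+o(1)F .
\]
This is less than $F_t$ when $N$ and $n$ are large. So $u_n\le F$, which yields $r_0$. Together with the convergence, this improves the bound $u_n\le Ax^2$. By Lemma \ref{cont}, the interval is $[0,t_1]$.
\end{proof}

The next lemma is a version of the corner formation studied in \cite{ACV}. We include a proof because we also need its last claim. Write $g:=g^+$.

\begin{lemma}\label{corner}
There is $\sigma>0$ such that $\lambda^{-1}g(\lambda x,t_++\lambda t)\to\sigma(x+\sigma t)_+$ locally uniformly on $\{t\le0\}$ as $\lambda\to0$. Moreover, there are $\tau_k\to0^+$ such that
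\[
\lim_{k\to\infty}\ \sup_{0<x\le\sigma\tau_k/2}\frac{\tau_k\,g(x,t_+-\tau_k)}{x^2}=0 .
\]
\end{lemma}

\begin{proof}
By semiconvexity, $\sigma:=g_x(0^+,t_+)\ge0$ exists. Any limit $\bar g$ of the rescalings solves \eqref{pme} and is convex in $x$, so it is non-decreasing in $t$. Also $\bar g(x,0)=\sigma x_+$. Hence $0\le\bar g_x\le\sigma$ for $t\le0$.

Let $0\le\varphi\in C_c^\infty(0,\infty)$ have integral $1$, and test \eqref{pme} with $Y^{-1}\varphi(x/Y)$. As $Y\to\infty$, the right-hand side tends to the square of the slope of $\bar g$ at $+\infty$, which is at most $\sigma^2$. Since $\sigma x-\bar g$ is non-decreasing in $x$, it follows that $\sigma x-\bar g\le\sigma^2|t|$. So $\bar g\ge\sigma(x+\sigma t)_+$, and \eqref{lap} forces equality. (If $\sigma=0$, then $\bar g=0$ for $t\le0$.)

We claim that there are $\tau_k\to0^+$ and $C>0$ with
\begin{equation}\label{claim}
g(x,t_+-\tau_k)\le Cx^2\qquad\text{for }0\le x\le\tau_k/C .
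\end{equation}
This implies the lemma. Indeed, if $\sigma=0$, then (W) with $b=0$ and $d=\tau_k/C$ would bound $g/x^2$ up to $t_+$. So $\sigma>0$, and the last claim follows from \eqref{claim} and the convergence above.

To prove \eqref{claim}, fix $t_1\in[\frac12t_+,t_+)$ with $c_*(t_+-t_1)$ smaller than a universal constant. By Lemma \ref{limit}, $g(x,t_1)\le c_*x^2$ on $[0,r_0]$. For $r\le\frac12r_0$, let $g^r$ solve \eqref{pme} from time $t_1$, with datum $\min\{g,4c_*(x-r)_+^2\}$ for $x\le2r$ and $g$ for $x\ge2r$. Let $X_r(t)\ge0$ be the left endpoint of its support, so that $X_r(t_1)=r$. Since $0\le g^r\le g$, conservation of $\int(g-g^r)$ gives $\int_0^{X_r(t)}g\le3c_*r^3$. As $g_{xx}\ge-c_*$, we obtain
\begin{equation}\label{ahead}
g(x,t)\le Cc_*r^3/d\qquad\text{when }0<d\le r\text{ and }x\le X_r(t)-d .
\end{equation}

By \eqref{ahead} and (W), as long as $X_r\ge\frac r2$ we have
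\begin{equation}\label{wait}
g\le Cc_*x^2\quad\text{and}\quad g^{r/4}\le Cc_*\big(x-\tfrac r4\big)_+^2\qquad\text{for }x\le\tfrac{3r}8 .
\end{equation}
In particular, $X_r$ reaches $\frac r2$ at some time $t_r<t_+$.

Let $\vartheta(t):=(t-t_1)^{1/3}$. Let $v_r$ be the left derivative of $-X_r$ with respect to $\vartheta$ at time $t_r$, and put $q_r:=c_*\vartheta(t_+)^2r/v_r$. Concavity of $X_r$ in $\vartheta$ gives
\[
q_r\le2c_*(t_+-t_1)\qquad\text{and}\qquad c_*(t_+-t_r)\le\tfrac32q_r .
\]
Let $d:=rq_r^{1/4}$, and let $s\in[t_r,t_+]$ be the last time at which $X_r\ge\frac r4+2d$. By \eqref{ahead} and \eqref{wait}, we can apply (W) to $g^{r/4}$ on $[t_r,s]$, with $b=\frac r4$ and $\alpha=Cc_*q_r^{-3/4}$. It gives $X_{r/4}(s)=\frac r4$. Hence $s<t_{r/4}$ and $X_r(s)=\frac r4+2d$.

Put $\Delta:=\vartheta(t_{r/4})-\vartheta(s)$. From $X_{r/4}\le X_r$ and concavity we get $v_r\Delta\le\frac r8+2d$ and $v_{r/4}\Delta\ge\frac r8$. Therefore
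\[
v_{r/4}\ge\frac{v_r}{1+16q_r^{1/4}},\qquad\text{and so}\qquad q_{r/4}\le\frac{q_r}2 .
\]
Along $r_k:=4^{-k}r_0$, the speeds $v_{r_k}$ are thus bounded below by a positive constant. So $\tau_k:=t_+-t_{r_k}\le Cr_k$, and \eqref{wait} gives \eqref{claim}.
\end{proof}

\head{Proof of Theorems \ref{T1} and \ref{T2}.}
Take $\nu=0$ and $\nu=1$, respectively, with even $\psi_n$ in the second case. Let $\Lambda:=1+2\|\psi'\|_{L^\infty}/\sigma$, and take $K,\eta$ as in Lemma \ref{law}. For $f_n$, consider
\[
t_0:=\frac{t_+-\tau_k}{\eps_n},\qquad\ell:=\sigma\tau_k,\qquad w:=\sigma\eps_n .
\]
For large $n$ the first alternative in \eqref{alt} holds. The function \eqref{resc} at time $0$ is
\[
u(x,0)=\frac{u_n(\sigma\tau_kx,\,t_+-\tau_k)}{\sigma^2\tau_k}\le\Lambda|x| .
\]

Let first $n\to\infty$ and then $k\to\infty$. By Lemmas \ref{limit} and \ref{corner}, $u(\cdot,0)\to\bar u(\cdot,0)$ locally uniformly on $[0,\infty)$, and $u(x,0)/x^2\to0$ uniformly on $(0,\frac12]$. If $\nu=0$, then $g^-/x^2$ is bounded up to time $t_+<t_-$, so also $u(x,0)/x^2\to0$ uniformly on $(-\infty,0)$.

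Hence for a large fixed $k$, a small $\Pi$, and all large $n$, the quadruple $(t_0,\ell,w,\Pi)$ is admissible with excess at most $\eta$. Lemma \ref{law} now gives all the claims for $f_n$. Since the sequence $(\eps_n,\psi_n)\to(0,\psi)$ was arbitrary, both theorems follow. We also obtain $|\eps_nT-t_+|\le\tau_k$, which proves Remark 2. \qed

\end{document}
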